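\documentclass[10pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\FF}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dd}{\mathrm d}
\newcommand{\bd}{\mathbf d}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cs}{cs}
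\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Wit}{Wit}

\title{Quantization of the holomorphic $\sigma$-model\\ on an arbitrary complex manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The holomorphic $\sigma$-model describes holomorphic maps from a complex manifold $\Sigma$ of dimension $d$ to a complex manifold $X$. Given a trivialization of the Riemann--Roch class $[\td(\Sigma)\ch(X)]_{d+1}$, we construct its Batalin--Vilkovisky quantization for every $\Sigma$ and around every family of holomorphic maps. The vanishing of this class is also necessary when $\Sigma$ and $X$ are compact K\"ahler, and when $\Sigma$ is a Riemann surface and $X$ is arbitrary. The analytic input is a local index theorem valid for every Hermitian metric. On a Riemann surface the observables recover chiral differential operators, and we compute the partition function in every genus. It is a product over a Schottky group that reduces to the Witten class in genus one.
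\end{abstract}

\maketitle

\part*{Introduction}

The holomorphic $\sigma$-model has as its fields a map $\gamma$ from a connected complex $d$-manifold $\Sigma$ to a complex $n$-manifold $X$ and a conjugate momentum $\beta$. Its action is $\int\langle\beta,\dbar\gamma\rangle$, and for $d=1$ it is the curved $\beta\gamma$ system. Integrating out $\beta$ leaves the determinant of $\dbar$ on $\gamma^*T_X$, so the Grothendieck--Riemann--Roch theorem suggests that the anomaly is
\[
\fa(\Sigma,X)=\sum_{k=1}^{d+1}\td_{d+1-k}(\Sigma)\,\ch_k(X)\ \in\ H^{d+1}(\Sigma\times X,\Omega^{d+1}_{cl}).
\]
For $d=1$ this is the reasoning of Witten \cite{Wit} and Nekrasov \cite{Nek}. It concerns a determinant line on a compact source, and it does not supply the local counterterms that a Batalin--Vilkovisky (BV) quantization requires.

Rigorous constructions have started from a flat source and have stayed near the constant maps. Costello \cite{WG2} quantized the model on $\CC$ and on elliptic curves when $\ch_2(X)=0$, and found the Witten class as its partition function. Gorbounov, Gwilliam and Williams \cite{GGW} rebuilt this quantization by formal geometry and proved that its factorization algebra recovers the chiral differential operators (CDOs) of $X$. They also computed the conformal anomaly and indicated how it governs descent to curves of higher genus. Williams \cite{Wil} treated the source $\CC^d$, where the obstruction is $\ch_{d+1}(X)$.

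Several recent papers bear on curved sources. Wang and Yan \cite{WY} prove that holomorphic Feynman integrals converge on closed real-analytic K\"ahler manifolds and express anomalies as boundary integrals. Gui and Williams \cite{GW} prove a local Riemann--Roch theorem for higher Virasoro algebras. Gui \cite{Gui} constructs the trace map for a \emph{linear} target on any curve, as a first step toward a Witten genus in higher genus. A physical proposal for such a genus, for the supersymmetric model, is due to Alvarez and Singer \cite{AS}.

In this paper we remove both the restriction on the source and the restriction to constant maps.

\begin{thmA}
Let $\Sigma$ and $X$ be complex manifolds. Each trivialization of $\fa(\Sigma,X)$ yields a BV quantization of the holomorphic $\sigma$-model around every smooth family of holomorphic maps $\Sigma\to X$. It is compatible with pullback of families and independent of auxiliary choices up to homotopy.
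\end{thmA}

The next theorem is a converse. It assumes no symmetry of the quantization.

\begin{thmB}
Suppose the model admits a quantization around the constant maps, even just modulo $\hbar^2$. Then:
\begin{enumerate}
\item The image of $\fa(\Sigma,X)$ in $H^{2d+2}(\Sigma\times X,\CC)$ vanishes.
\item For each closed $(1,1)$-form $\kappa$ on $\Sigma$ with compact support,
\[
\Big(\int_\Sigma \td_{d+1-k}(\Sigma)\,\kappa^{k-1}\Big)\ch_k(X)=0\quad\text{in } H^k(X,\Omega^k_{cl}).
\]
Here $2\le k\le d+1$, and $k=1$ is allowed if $\Sigma$ is compact.
\end{enumerate}
Consequently a quantization exists if and only if $\fa(\Sigma,X)=0$ in each of these cases: $\Sigma$ and $X$ are compact K\"ahler; $\Sigma$ is a Riemann surface; $\Sigma$ is compact K\"ahler and $d\le3$. Moreover, an arbitrary $X$ admits a quantization for every source of dimension $d$ if and only if $\ch_1(X),\dots,\ch_{d+1}(X)$ vanish.
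\end{thmB}

For example, a holomorphic symplectic target can be quantized on every Calabi--Yau source of even dimension. The target $\mathbb P^1$ can be quantized on $\CC^2$ but not on a K3 surface.

For curves we also identify the observables and the partition function. As in \cite{GGW}, the latter is the exponential of the one-loop effective action on the zero modes.

\begin{thmC}
Let $\Sigma$ be a Riemann surface and let $\alpha_1,\alpha_2$ trivialize $\ch_1(X),\ch_2(X)$. On each coordinate disk, the resulting quantization around the constant maps is homotopic to that of \cite{GGW}, so its factorization algebra recovers ${\rm CDO}_{X,\alpha_2}$. If $\Sigma$ is compact and uniformized by a Schottky group $\langle L_1,\dots,L_g\rangle$, the partition function is
\[
\Wit_\Sigma(X)=\prod_{j=1}^g\det\frac{x_j/2}{\sinh(x_j/2)}\ \prod_{[w]}\prod_{m\ge1}\frac{(1-q_w^m)^n}{\det\big(1-q_w^m\rho(w)\big)}
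\]
in $\bigoplus_k H^k\big(X,\Lambda^k(\Omega^1_X\otimes\CC^g)\big)$. Here $x_j$ is the Atiyah class of $T_X$ placed in the $j$th copy of $\Omega^1_X$, and $\rho(L_j)=e^{x_j}$. The product runs over primitive conjugacy classes $[w]$, with multipliers $q_w$. It is understood as a ratio of Fredholm determinants, which is always defined.
\end{thmC}

Let us describe the method. The usual Dolbeault Laplacian does not have the Todd form as its index density unless the metric is special \cite{GNP}, a difficulty that Bismut \cite{Bis} overcame with a hypoelliptic operator. We instead replace $\dbar^*$ by the operator that the K\"ahler identities would give for it. The resulting Laplacian is elliptic and commutes with $\dbar$, although it is not self-adjoint, and its index density is a Todd form for every Hermitian metric. We use it to renormalize the sum of all wheels at once. The anomaly is then exactly a Todd form times a Chern--Simons form, and formal geometry provides the counterterm.

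\begin{rmk*}
We do not know whether $\fa(\Sigma,X)=0$ is necessary for every pair outside the cases listed in Theorem B. Our closed formula for the partition function covers only curves and constant maps. We quantize around the nonconstant maps but do not integrate over their moduli.
\end{rmk*}

\subsection*{Overview}
Part I contains the analysis and makes no mention of the target. Part II constructs the field theory and proves Theorems A and B. Part III specializes to Riemann surfaces and proves Theorem C.

Commutators and traces follow the Koszul sign rule. The group $H^k(Y,\Omega^k_{cl})$ is the cohomology in degree $2k$ of the smooth forms with at least $k$ holomorphic differentials. We omit powers of $2\pi i$ from characteristic forms, so that
\[
\ch(\nabla)=\tr e^{-\nabla^2},\qquad \td(\nabla)=\det\frac{\nabla^2}{e^{\nabla^2}-1},\qquad
\cs(\nabla,\nabla+A)=\int_0^1\tr\big(Ae^{-(\nabla+sA)^2}\big)\,ds .
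\]
The differential of the last form is $\ch(\nabla)-\ch(\nabla+A)$. From now on $[\,\cdot\,]_m$ denotes the component of total degree $m$.

\part*{Part I: Heat kernels on a Hermitian manifold}

The goal of this part is a renormalized determinant of $\dbar$ whose anomaly is known exactly. We use the superconnections of Quillen and Bismut and a variant of Getzler's rescaling \cite{BGV}. We rescale only the antiholomorphic variables, as is done for Feynman integrals in \cite{WY}.

\section{A local index theorem}

\subsection{The setting}
Let $E$ be a vector bundle with connection $\nabla$ on $S\times\Sigma$, where $S$ is a smooth manifold. Let $B$ be the algebra of forms on $S$ with coefficients in formal power series in some graded variables. (In Part II these are the fields $\gamma$.) We call elements of $\Omega^*(S)$ \emph{constant}, and we call \emph{small} the elements of the ideal generated by the variables and $\Omega^{>0}(S)$. We suppose that $B$ has a differential $\dd$ that extends the de Rham differential and preserves this ideal. Formulas are read order by order in the ideal.

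Extend $\nabla$ to $B$-valued forms on $\Sigma$ by the Leibniz rule and write
\[
\nabla=D_0+dz^a\nabla_a .
\]
Thus $D_0$ acts on $B$-valued $(0,*)$-forms, and it is locally $\dd+\dbar$ plus a matrix. We assume that $R=D_0^2$ is small, which says that each $E_s$ is holomorphic.

Fix a Hermitian metric $h$ on $\Sigma$, which may depend on $s\in S$. Let $\iota_b$ be contraction with $\partial/\partial\bar z^b$ and put
\[
Q=-h^{a\bar b}\,\iota_b\nabla_a .
\]
Here $\nabla_a$ differentiates the coefficients of the $d\bar z^I$, so $Q$ is independent of the coordinates. In general $Q^2\ne0$. The part $\Delta$ of $[D_0,Q]$ of degree zero on $S$ has the scalar principal symbol of $-h^{a\bar b}\partial_a\partial_{\bar b}$.

Let $u$ be a small $B$-valued classical pseudodifferential operator of order $\le 0$ and total degree one. Set $\BB_u=D_0+u+tQ$, so that
\begin{equation}\label{square}
\BB_u^2=(D_0+u)^2+t[D_0+u,Q]+t^2Q^2 .
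\end{equation}
The three terms have degrees $2$, $0$, $-2$, and the first is small. We define $e^{-\BB_u^2}$ by the Duhamel expansion around $e^{-t\Delta}$. In each degree and at each order this is a finite sum.

Let $\Gamma^a_{bc}=h^{a\bar e}\partial_bh_{c\bar e}$. The matrix $\varpi^a_b=\Gamma^a_{bc}\,dz^c$ defines a connection on $T_\Sigma$ that differs from the Chern connection by its torsion. It is compatible with the holomorphic structure, and $\td$ denotes its Todd form.

\subsection{The index density}

\begin{thm}\label{index}
Suppose that $u$ and $v$ are $B$-valued $(0,*)$-forms with values in ${\rm End}\,E$, with $u$ as above. As $t\to0$, the supertrace of the kernel of $v\,e^{-\BB_u^2}$ on the diagonal converges to the $(d,d)$-component of
\[
(2\pi i)^{-d}\,\td\cdot\tr\big(v\,e^{-\FF}\big),\qquad \FF=(\nabla+u)^2 .
\]
\end{thm}

\begin{proof}
\emph{Rescaling.} Work near a point $p$. Let $\epsilon^b$ be multiplication by $d\bar z^b$, and put
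\[
\xi_b=t\partial_{\bar b},\qquad \chi_b=t\iota_b,\qquad \psi^a=-h^{a\bar b}\chi_b ,
\]
so that $tQ=\psi^a\nabla_a$. Consider the algebra generated over $\CC[t]$ by the $B$-valued matrix functions and by $\epsilon,\chi,\xi,\partial_a$. Modulo $t$, the elements $\epsilon,\chi,\xi$ are central. With $D=D_0+u$ we have
\[
\BB_u^2=\big([D,\psi^b]+\psi^a\partial_a\psi^b\big)\nabla_b+D^2-\psi^a[D,\nabla_a]+\tfrac12\psi^a\psi^b[\nabla_a,\nabla_b].
\]
Since $[\dbar,\chi_b]=\xi_b$, this operator lies in our algebra, and
\begin{equation}\label{limit}
\BB_u^2\equiv U^a\nabla_a+\FF(\psi)\pmod t .
\end{equation}
Here $\FF(\psi)$ is $\FF$ with $\psi^a$ in place of $dz^a$, and $U^a=\delta\psi^a$ for the derivation
\[
\delta=\dd+\epsilon^b\partial_{\bar b}+\psi^a\partial_a+\xi_b\,\partial/\partial\chi_b .
\]

\emph{The diagonal.} We use the symbolic computation of heat coefficients \cite[Ch.~1]{Gil}. Let $\zeta_a$ be the symbol of $\partial_a$ and put $\eta^a=h^{a\bar b}(p)\xi_b$. One takes the full symbol at $p$ of $\sum_m(-\BB_u^2)^m/m!$, factors out the Gaussian $e^{\zeta\cdot\eta}$, and integrates the remaining series against it term by term. Finitely many terms contribute to each power of $t$. The integral sends a polynomial $f$ to
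\[
\frac{\det h}{(\pi t)^d}\,\exp(-\partial_\zeta\cdot\partial_\eta)f\,\big|_{\zeta=\eta=0}
\]
times Lebesgue measure.

The supertrace over $\Lambda^{0,*}$ kills every ordered monomial in $\epsilon,\chi$ except the top one, and it sends $\prod_a\psi^a\epsilon^a$ to $(-t)^d/\det h$. Hence no negative powers of $t$ occur, and the limit can be computed from \eqref{limit}. Now $(-1/\pi)^d$ times Lebesgue measure is $(2\pi i)^{-d}\prod_a dz^ad\bar z^a$. So, on replacing $\psi$ by $dz$, the limit is $(2\pi i)^{-d}$ times the top component of
\[
\mathcal I=\exp(-\partial_\zeta\cdot\partial_\eta)\big(e^{-\zeta\cdot\eta}\tr(v\sigma)\big)\big|_{\zeta=\eta=0},
\]
where $\sigma$ is the symbol of $\exp(-U^a\nabla_a-\FF(\psi))$.

\emph{The flow.} The last operator is the exponential of a first order operator in the holomorphic variables. Hence $\sigma=e^{\zeta\cdot w(\eta)}M(\eta)$, where $w$ is the displacement of $p$ under the formal time-one flow of $-U$, and $M$ is the accompanying transport. At $p$ we have $-U=\eta$ modulo $\psi$. So $w=\eta+r(\eta)$, with $r$ in the ideal generated by the nilpotent $\psi^a$ and the $\eta^a\eta^b$. The Lagrange--Abhyankar inversion formula \cite[Ch.~III]{BCW} gives
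\[
\mathcal I=\sum_\mu\frac{(-1)^{|\mu|}}{\mu!}\,\partial_\eta^\mu\big(r^\mu\tr(vM)\big)\Big|_{\eta=0}
=\frac{\tr(vM)}{\det(\partial w/\partial\eta)}\Big|_{\eta=\eta_0},
\]
where $\eta_0$ is the unique nilpotent zero of $w$. It is the value at which $U$ vanishes at $p$. For this value the flow fixes $p$, so
\[
M=e^{-\FF(\psi)},\qquad \frac{\partial w}{\partial\eta}=\frac{e^L-1}{L},\qquad L^a_b=-\partial_bU^a(p).
\]

\emph{The curvature.} We have $\partial_b\psi^a=-\varpi^a_b(\psi)$ and $[\partial_b,\delta]=(\partial_b\psi^c)\partial_c$. Therefore
\[
\partial_bU^a=-\delta\varpi^a_b+\varpi^c_b\varpi^a_c=-(\delta\varpi+\varpi^2)^a_b .
\]
Where $U=\delta\psi$ vanishes, $\delta$ acts on $\varpi$ as the exterior derivative. Thus $L$ is the curvature of $\varpi$, and $\det(\partial w/\partial\eta)^{-1}=\td$.
\end{proof}

\section{The renormalized determinant}

We write as though $\Sigma$ were compact. Remark \ref{noncompact} treats the general case.

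\subsection{A renormalized supertrace}

\begin{dfn}
Let $\Phi(u)$ be the coefficient of $t^0$ in the expansion as $t\to0$ of
\[
\Big[\int_0^1\Str\big(u\,e^{-\BB_{su}^2}\big)\,ds\Big]_1 .
\]
\end{dfn}

This is a superconnection version of Leutwyler's formula for the consistent anomaly \cite{Leu}. To see that the expansion exists, move the heat operators in each Duhamel term to the right, using
\[
e^{-s\Delta}T\sim\sum_j\frac{(-s)^j}{j!}({\rm ad}\,\Delta)^j(T)\,e^{-s\Delta}.
\]
This series is asymptotic because ${\rm ad}\,\Delta$ raises order by at most one. We obtain terms
\begin{equation}\label{terms}
t^j\Str(Te^{-t\Delta}),
\end{equation}
where $T$ is a product of differential operators and factors $u$ or $[D_0,u]$. By \cite[Theorem 2.7]{GS}, the kernel of $Te^{-t\Delta}$ on the diagonal has an expansion in powers of $t^{1/2}$, possibly multiplied by $\log t$. Its coefficients are smooth, and it is uniform in parameters. Only finitely many terms \eqref{terms} contribute to $\Phi(u)$ at each order.

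\begin{lemma}\label{Phi}
\begin{enumerate}
\item If $u'-u$ is smoothing, then $\Phi(u')-\Phi(u)=\Str(u'-u)$.
\item If $(D_0+u)^2=0$, then $\dd\Phi(u)$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each Duhamel term of the difference contains a smoothing factor, so it converges to its value at $t=0$. At $t=0$ the exponent has degree two, so only $\Str(u'-u)$ has degree one.

(2) We have $\partial_s\BB_{su}^2=[\BB_{su},u]$ and $\Str[\BB_{su},T]=\dd\Str T$. Hence
\[
\dd\int_0^1\Str\big(ue^{-\BB_{su}^2}\big)ds=\Str e^{-\BB_0^2}-\Str e^{-\BB_u^2}.
\]
The first term on the right is constant. By \eqref{square} the second has no component of positive degree.
\end{proof}

\subsection{Parametrices}

\begin{dfn}
A \emph{parametrix} is a properly supported pseudodifferential operator $P$ of order $-1$, with coefficients in $\Omega^*(S)$ and of total degree $-1$, such that
\[
K_P=1-[D_0,P]+PRP
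\]
is smoothing.
\end{dfn}

Parametrices exist. By ellipticity, choose $P_0$ of degree zero on $S$ with $[\dbar,P_0]\equiv1$ modulo smoothing operators, where $\dbar$ is the Dolbeault operator of $E_s$. For any $P$, direct expansion gives
\[
[D_0,K_P]=PRK_P-K_PRP .
\]
Suppose $K_P$ is smoothing in degrees $<m$ on $S$. As $R$ has positive degree on $S$, the next component satisfies $[\dbar,K_P^{(m)}]\equiv0$. Adding $P_0K_P^{(m)}$ to $P$ makes that component smoothing. This induction ends at $m=\dim S$. Applied to a linear interpolation, it joins any two parametrices over $S\times[0,1]$.

We fix one parametrix and consider those that differ from it by smoothing operators. Their supports can be made arbitrarily close to the diagonal.

\subsection{The determinant and its anomaly}
Let $A$ be a small $B$-valued $(0,*)$-form of degree one with values in ${\rm End}\,E$. Suppose that $D=D_0+A$ satisfies $D^2=0$, and put $G_P=1+PA$. Then
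\begin{equation}\label{conj}
G_PDG_P^{-1}=D_0-PR+K_PAG_P^{-1}.
\end{equation}
Indeed, both $G_PD$ and $(D_0-PR)G_P+K_PA$ equal $D_0+A-PR-PD_0A$.

Adjoin a parameter $r\in[0,1]$ to $S$, so that $D_0$ and $D$ now include $dr\,\partial_r$. Put $G=1+rPA$ and $u_P=GDG^{-1}-D_0$. Write
\[
\Phi(u_P)=\varphi(r)-dr\,w(r),\qquad W_P=\int_0^1w(r)\,dr .
\]
We regard $W_P$ as the renormalized value of $\Str\log G_P$.

\begin{prop}\label{det}
Modulo constants,
\begin{align}
W_{P'}-W_P&=\Str\log(G_{P'}G_P^{-1}),\label{RG}\\
\dd W_P+\Str(K_PAG_P^{-1})&=\Theta,\label{anom}
\end{align}
where $\Theta=(2\pi i)^{-d}\int_\Sigma[\td\cdot\cs(\nabla,\nabla+A)]_{2d+1}$.
\end{prop}

\begin{proof}
The $dr$-component of $u_P$ is $-dr\,\dot GG^{-1}$, and $u_{P'}-u_P$ is smoothing. Lemma \ref{Phi}(1) gives $w'-w=\Str(\dot G'G'^{-1}-\dot GG^{-1})$. Since $G'G^{-1}-1$ is smoothing, this equals $\partial_r\Str\log(G'G^{-1})$, which proves \eqref{RG}.

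By Lemma \ref{Phi}(2), $\Phi(u_P)$ is closed modulo constants, so $\dd W_P+\varphi(1)=\varphi(0)$. By \eqref{conj} and Lemma \ref{Phi}(1), $\varphi(1)$ is $\Str(K_PAG_P^{-1})$ plus the constant $\Phi(-PR)$. Finally $\varphi(0)=\Phi(A)$, which equals $\Theta$ by Theorem \ref{index} with $u=sA$ and $v=A$.
\end{proof}

\begin{rmk}\label{noncompact}
In Part II the form $A$ depends locally on a field $\gamma$. If $\Sigma$ is not compact, we discard constants and evaluate on compactly supported fields. Each remaining term has one compactly supported factor and finitely many properly supported ones. We may then take $e^{-t\Delta}$ from any Laplace-type operator on a closed manifold that agrees with $\Delta$ on a sufficiently large neighborhood of the support. Heat kernels are $O(t^\infty)$ off the diagonal. Hence the expansions do not depend on this choice, and the identities above hold modulo $O(t^\infty)$, which is all that we used.
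\end{rmk}

\part*{Part II: The $\sigma$-model and its quantization}

We now describe the target by Gelfand--Kazhdan formal geometry, following \cite{WG2,GGW}. We show that the determinant of Part I is a one-loop effective action, and we determine when its anomaly can be cancelled.

\section{The classical theory}

\subsection{Recollections on formal geometry}
Let $T$ be the holomorphic tangent bundle of $X$, and fix a formal exponential \cite[Part I]{GGW}. Choose a local frame of $T$, with fiber coordinates $y^i$. The Grothendieck connection is a one-form $\omega^i(y)\partial_i$ on $X$ with values in formal vector fields, and it satisfies $d_X\omega^i=\omega^j\partial_j\omega^i$. Its linear part is a connection $\nabla$ on $T$ compatible with the holomorphic structure. Write $N(y)$ for the rest and put $A=\partial N/\partial y$. The form $N(0)$ has type $(1,0)$, and $A(0)=0$.

Let $(\cC,\bd)$ be the de Rham complex of the formal neighborhood of the zero section of $T$ over $\Sigma\times X$. Locally it is $\Omega^*(\Sigma\times X)[[y]][\bd y]$. Put $\theta=\bd y+\omega(y)$, and let $F^p$ be the $p$th power of the ideal generated by the $\theta^i$ and the $dz^a$. Flatness of $\omega$ gives
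\begin{equation}\label{atiyah}
\bd\theta^i=-\partial_j\omega^i\,\theta^j,\qquad (\nabla+A)^2=\theta^k\partial_kA .
\end{equation}
The second expression is the formal Atiyah class.

The complex $F^p\cC$ is a fine resolution of $\Omega^{\ge p}_{\Sigma\times X}$. To see this, let $w^i$ be the coordinates of $\exp_x(y)$ in a holomorphic chart, so that $\bd w=(\partial w/\partial y)\theta$. In the variables $x$ and $w-x$, each graded piece of $F$ is a Dolbeault complex tensored with a Koszul complex. The frame $\partial/\partial w$ is horizontal for $\nabla+A$ modulo $F^1$, so $\ch_k(\nabla+A)\in F^k$ represents $\ch_k(X)$.

\begin{dfn}
A \emph{trivialization} of $\fa(\Sigma,X)$ is an element $\alpha\in F^{d+1}\cC$ of degree $2d+1$ with $\bd\alpha=[\td\cdot\ch(\nabla+A)]_{2d+2}$.
\end{dfn}

Trivializations exist exactly when $\fa(\Sigma,X)=0$. Modulo $\bd F^{d+1}$ they form a torsor over $H^d(\Sigma\times X,\Omega^{d+1}_{cl})$.

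\subsection{Fields around a family of maps}
Let $f:S\times\Sigma\to X$ be smooth, with each $f_s$ holomorphic. The \emph{constant maps} are the family in which $S=X$ and $f$ is the projection. Put $E=f^*T$, with the connection pulled back from $\nabla$. The fields are
\[
\gamma\in\Omega^{0,*}(\Sigma,E),\qquad \beta\in\Omega^{d,*}(\Sigma,E^\vee)[d-1],
\]
and the action is $\langle\beta,D_0\gamma+N(\gamma)\rangle$. Here $N(\gamma)$, and likewise $A(\gamma)$, is obtained by pulling back along $f$, substituting $\gamma$ for $y$, and discarding terms that contain some $dz^a$.

Let $B$ be the algebra of formal functionals of $\gamma$ with coefficients in $\Omega^*(S)$. We view $\gamma$ as a $B$-valued form of degree zero. The classical differential $\dd$ on $B$ is determined by the equation
\begin{equation}\label{MC}
D_0\gamma+N(\gamma)=0 .
\end{equation}
Pullback and the substitution $y\mapsto\gamma$ define a map of dg algebras $\ev$ from $\cC$ to the $B$-valued forms on $\Sigma$, with differential $\bd=\dd+\dbar+\partial$. Equation \eqref{MC} says that $\ev(\theta)$ lies in the ideal generated by the $dz^a$. Hence
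\begin{equation}\label{vanish}
\ev(F^{d+1})=0 .
\end{equation}
Also \eqref{atiyah} shows that $D=D_0+A(\gamma)$ has square zero. So we are in the setting of Part I.

\section{BV quantization}

\subsection{Recollections on effective actions}
A \emph{BV quantization} \cite{Cos,CG} is a family of effective interactions $I[P]$, defined modulo constants, that satisfies the renormalization group equation, the quantum master equation, and locality. \emph{Locality} means that the Taylor components have proper support and smooth first derivative, that their supports shrink to the small diagonal with the support of $P$, and that the classical interaction is recovered modulo $\hbar$.

The master equation at $P$ is the conjugate of the formal master equation by the renormalization group operator. Since $D_0^2=R$, the formal equation contains the term $\langle\beta,R\gamma\rangle$. Conjugation therefore changes the linear differential to $D_0-PR$ and the kernel of the BV Laplacian to $K_P$. For $R=0$ this is Costello's equation, and for constant maps the curvature correction is that of Li and Li \cite{LL}. For constant maps we use the usual scalar parametrices, whose squares are smoothing.

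Put $\gamma_P=\gamma+PN(\gamma)$. This is a formal change of coordinates with Jacobian $G_P$. Define $N_P$ by $N_P(\gamma_P)=N(\gamma)$.

\begin{lemma}\label{reduce}
Given functionals $V_P(\gamma)$, define $I[P]=\langle\beta,N_P\rangle+\hbar I_1[P]$ by $I_1[P](\gamma_P)=-V_P(\gamma)$. This family satisfies the renormalization group equation if and only if $V_P$ satisfies \eqref{RG}. It satisfies the quantum master equation if and only if
\begin{equation}\label{QME}
\dd V_P+\Str(K_PAG_P^{-1})=0
\end{equation}
modulo constants. In any quantization, the part of the coefficient of $\hbar$ that is independent of $\beta$ obeys the same two equations.
\end{lemma}

\begin{proof}
Each vertex has at most one $\beta$-leg, so the connected graphs are trees, and wheels with trees attached. In the flow from $P$ to $P'$, the trees invert the map
\[
\gamma_P\mapsto\gamma_{P'}=\gamma_P+(P'-P)N_P(\gamma_P).
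\]
The wheels sum to $-\Str\log$ of its Jacobian, which is $G_{P'}G_P^{-1}$. This proves the first claim.

Applying $D_0$ to \eqref{MC} gives $D_0N=-R\gamma$. It follows that
\[
(D_0-RP)N_P+R\gamma_P=0,\qquad (D_0-PR)\gamma_P+K_PN_P=0 .
\]
The first identity is the master equation modulo $\hbar$. The second says that $\dd$, written in the coordinate $\gamma_P$, is the classical differential at scale $P$. The BV Laplacian of $\langle\beta,N_P\rangle$ is the divergence of the vector field $-K_PN_P$, which is $-\Str(K_PAG_P^{-1})$. So the term of order $\hbar$ is \eqref{QME}. There are no higher terms, as $I_1$ is independent of $\beta$.

For the last claim, note that at order $\hbar$ both equations split according to the degree in $\beta$.
\end{proof}

\subsection{The pre-theory}
Take $V_P=W_P$. It satisfies \eqref{RG} by Proposition \ref{det}, and we claim that it satisfies locality.

Each Taylor component of $W_P$ is a finite sum of coefficients of terms \eqref{terms}. There $T$ is a product of differential operators and of boundedly many operators supported in ${\rm supp}\,P$, and the inputs enter as multiplication operators. Such a product vanishes unless the supports of consecutive inputs are linked by a bounded chain in ${\rm supp}\,P$. This gives the conditions on supports. By cyclicity, any chosen input may be placed first before the heat operators are moved. It is then paired with a smooth density, which gives the smooth first derivative. These properties are preserved by the substitution $\gamma\mapsto\gamma_P$ and its inverse.

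Thus $W_P$ defines a pre-quantization, and by \eqref{anom} its obstruction is the local functional $\Theta$.

\subsection{The quantum correction}

\begin{proof}[Proof of Theorem A]
Let $\alpha$ be a trivialization and put
\[
\Xi=[\td\cdot\cs(\nabla,\nabla+A)]_{2d+1}\in\cC .
\]
Then $\bd(\Xi+\alpha)=[\td\cdot\ch(\nabla)]_{2d+2}$ is pulled back from $\Sigma\times X$. Let $H$ be the homotopy operator of the Poincar\'e lemma for the scaling of the fibers of $T$, and put $\lambda=H(\Xi+\alpha)$. Since $H$ kills pullbacks, $\Xi+\alpha-\bd\lambda$ is a pullback too. By \eqref{vanish} and Stokes' theorem,
\[
\int_\Sigma\ev\Xi=\dd\int_\Sigma\ev\lambda\quad\text{modulo constants}.
\]

It remains to compare the left side with $\Theta$. We have $\ev A=A(\gamma)+A'$, where each term of $A'$ contains a $dz^a$. Put $\nabla_1=\nabla+A(\gamma)$ and $\nabla_2=\nabla_1+A'$. Integrating the Chern character over the triangle of connections with vertices $\nabla,\nabla_1,\nabla_2$ gives a form $\tau$, local in $\gamma$, with
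\[
\cs(\nabla,\nabla_2)=\cs(\nabla,\nabla_1)+\cs(\nabla_1,\nabla_2)+\bd\tau .
\]
Since $D^2=0$, each term of the curvature of $\nabla_1+sA'$ contains a $dz^a$. So $[\cs(\nabla_1,\nabla_2)]_{2k-1}$ contains at least $k$ of them, and its product with $\td_{d+1-k}$ is zero. Therefore $\Theta=\dd C_\alpha$ modulo constants, where
\[
C_\alpha=(2\pi i)^{-d}\int_\Sigma\big(\ev\lambda-[\td\cdot\tau]_{2d}\big).
\]
(For the constant maps, $A'=0$ and $\tau=0$.) The functional $C_\alpha$ is local and independent of $P$. By Lemma \ref{reduce}, $V_P=W_P-C_\alpha$ defines a quantization.

Every step commutes with pullback in $S$. The metric, the formal exponential, the parametrix, and the representative of the trivialization can each be varied over an interval. The construction over $S\times[0,1]$ then gives the required homotopy.
\end{proof}

\section{The obstruction}

We now work around the constant maps. Let $\cJ$ be the algebra of forms on $\Sigma\times X$ with coefficients in formal functions of the holomorphic jet of $\gamma$. It is locally generated by symbols $\gamma^i_\mu=\partial^\mu\gamma^i$, and by \eqref{MC} its differential is
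\[
\bd\gamma_\mu=dz^a\gamma_{\mu+a}-\partial^\mu\big(\omega(\gamma)\big).
\]
The map $\ev$ factors through $\cJ$.

\begin{lemma}\label{Lambda}
If a quantization exists modulo $\hbar^2$, then $\ev\Xi=\bd\Lambda+c$ for some $\Lambda\in\cJ$ and $c\in\Omega^*(\Sigma\times X)$.
\end{lemma}

\begin{proof}
Lemma \ref{reduce} provides functionals $V_P$ satisfying \eqref{RG} and \eqref{QME}. The difference $W_P-V_P$ is independent of $P$. So it is supported on the diagonal and has smooth first derivative, and hence it is local. Its differential is $\Theta$.

It therefore suffices to see that integration is a quasi-isomorphism from $\cJ/\Omega^*(\Sigma\times X)$, shifted by $2d$, to the local functionals modulo constants. With all smooth jets of the components of $\gamma$ in place of holomorphic jets, this is the algebraic Poincar\'e lemma \cite[Ch.~5, \S6]{Cos}. To compare the two kinds of jets, use the finite filtration by form degree on $\Sigma\times X$. The leading differential is dual to $\dbar$ on jets, and by the formal Dolbeault lemma its cohomology is the algebra of functions of holomorphic jets.
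\end{proof}

\begin{proof}[Proof of Theorem B]
Apply $\bd$ to the identity of Lemma \ref{Lambda}. By \eqref{vanish} we get $[\td\cdot\ch(\nabla)]_{2d+2}=\bd c$, which proves (1).

For (2), grade $\cC$ by the degree in $\theta$. Then $\bd=d'+d''$, where $d'$ preserves this degree and $d''=\theta^i\partial_i$ raises it by one. Write $\kappa=dz^a\wedge\kappa_a$. Since $\kappa$ is closed, $\kappa_{\mu+a}=\partial^\mu\kappa_a$ is a well-defined $\dbar$-closed $(0,1)$-form for each nonzero multi-index $\mu+a$. Define a map $\pi:\cJ\to\cC$ of $\mathbb Z/2$-graded $\Omega^*(\Sigma\times X)$-algebras by
\[
\pi(\gamma^i)=y^i,\qquad \pi(\gamma^i_\mu)=\kappa_\mu\theta^i\quad(\mu\ne0).
\]
It is independent of coordinates, as the $\kappa_\mu$ transform like the derivatives of a function. We claim that
\begin{equation}\label{pi}
\pi\circ\bd=(d'+\kappa\,d'')\circ\pi .
\end{equation}
On $\gamma$ both sides give $\kappa\theta-\omega(y)$. For $\mu\ne0$, the terms of $\partial^\mu(\omega(\gamma))$ with two or more derivatives of $\omega$ are killed by $\pi$, because the $\theta^i$ anticommute. By \eqref{atiyah}, both sides then send $\gamma_\mu$ to $\partial\kappa_\mu\,\theta+\kappa_\mu\,\partial_j\omega\,\theta^j$.

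Let $\pi_{k-1}$ be the component of $\pi$ of degree $k-1$ in $\theta$, and put
\[
\Pi_k=d''\circ\int_\Sigma\circ\ \pi_{k-1}.
\]
The integrand has compact support in $\Sigma$ under our hypothesis on $k$. The map $\Pi_k$ kills $\Omega^*(\Sigma\times X)$ and takes $d''$-closed values in $F^k$. By \eqref{pi} and Stokes' theorem, $\Pi_k\bd=-\bd\Pi_k$. So $\Pi_k(\ev\Xi)$ is exact in $F^k$.

Now $\pi\circ\ev$ multiplies a form of degree $j$ in $\theta$ by $\kappa^j$. Only the Todd form $\td_{d+1-k}$ pairs with $\kappa^{k-1}$, and in $\Xi$ it multiplies $[\cs]_{2k-1}$. The latter form has degree at most $k-1$ in $\theta$, while $\ch_k(\nabla+A)$ has degree exactly $k$ by \eqref{atiyah}. So $d''$ sends the part of $[\cs]_{2k-1}$ of degree $k-1$ to $-\ch_k(\nabla+A)$. Hence
\[
\Pi_k(\ev\Xi)=-\Big(\int_\Sigma\td_{d+1-k}\,\kappa^{k-1}\Big)\ch_k(\nabla+A),
\]
which proves (2).

We deduce the consequences, using Theorem A for existence. If $\Sigma$ and $X$ are compact K\"ahler, then $H^{d+1}(\Sigma\times X,\Omega^{d+1}_{cl})$ injects into de Rham cohomology, and (1) applies.

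In the other two cases it suffices by (2) to pair each nonzero class $\td_p(\Sigma)$ nontrivially with some $\kappa^{d-p}$. For a Riemann surface, any $\kappa$ with nonzero integral works; note that $\td_1=0$ if $\Sigma$ is open. Let $\Sigma$ be compact K\"ahler. A K\"ahler form works for $p=0$ and $p=d$, and Poincar\'e duality handles $p=d-1$. For $p=1<d$, the hard Lefschetz theorem shows that $\kappa\mapsto\int\td_1\kappa^{d-1}$ has nonzero derivative at a K\"ahler form. These are all the values of $p$ when $d\le3$.

Finally take $\Sigma=\mathbb P^d$ with the Fubini--Study form. The integrals in (2) are nonzero multiples of the coefficients of the Hilbert polynomial $\binom{m+d}{d}$, which are positive. So $\ch_1(X),\dots,\ch_{d+1}(X)$ vanish, and then $\fa(\Sigma,X)=0$ for every source of dimension $d$.
\end{proof}

\part*{Part III: Riemann surfaces}

In this part $d=1$ and we work around the constant maps. We use the trivialization $\alpha=\alpha_2+\td_1\alpha_1$, where $\alpha_k\in F^k$ is pulled back from $X$ and $\bd\alpha_k=\ch_k(\nabla+A)$. By the formal Poincar\'e lemma we may take $\alpha_k$ of degree exactly $k$ in $\theta$.

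\section{Comparison with chiral differential operators}

Write $A(\gamma)=A_0+A_1$ according to the form degree on $\Sigma$.

\begin{lemma}\label{wheels}
The functional $W_P$ depends only on $A_1$, and each of its terms is a single trace over $T$. For $k\ge3$, its part of degree $k$ in $A_1$ is $(-1)^{k-1}\Tr(PA_1)^k/k$, with the trace taken on functions.
\end{lemma}

\begin{proof}
Here $Q^2=0$, so in degree one the first term of \eqref{square} does not contribute. The coefficients of $A_1$ have degree zero in $B$. Those of $A_0$ and $R$, and the differentials of all these coefficients, have positive degree, so they cannot appear in $w(r)$. We may thus take $G=1+rPA_1$ on functions and
\[
u_P=-dr\,\dot GG^{-1}+u_1,\qquad u_1=(\dbar+A_1)G^{-1}-\dbar .
\]
In degree $m$ in $A_1$, the operators $\dot GG^{-1}$ and $u_1$ have orders at most $-m$ and $1-m$. Each term of $w$ contains $\dot GG^{-1}$ once, and every factor but the first comes with $tQ$. So the terms \eqref{terms} of degree $k$ have ${\rm ord}\,T\le2j-k$. For $k\ge3$ those with $j\ge1$ tend to zero. The term with $j=0$ tends to the degree $k$ part of $\Tr\dot GG^{-1}$. Now integrate over $r$.
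\end{proof}

\begin{prop}\label{cdo}
On a coordinate disk, our quantization is homotopic to the quantization of \cite{GGW} associated with $\alpha_2$.
\end{prop}

\begin{proof}
Our construction is local on $\Sigma$, so after a homotopy we may take $\Sigma=\CC$ with its flat metric. Then $\td_1=0$, and $\alpha_1$ plays no role.

The one-loop term of \cite{GGW} is the convergent sum of wheels, which is invariant under affine transformations of $\CC$. In the coordinates of Lemma \ref{reduce} it solves \eqref{RG}, so it differs from $W_P$ by a local functional $C(A_1)$. This functional is invariant under translations and rotations.

A dilation by $\ell$ acts on our renormalization by rescaling $t$, so it changes $C$ by a multiple of $\log\ell$. But it acts on each Taylor component of $C$ by a Laurent polynomial in $\ell$. Hence $C$ is invariant under dilations too. The only affine invariant Lagrangian in $A_1$ is linear in $\partial A_1$ and is a total derivative. Thus $C=0$.

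The form $\lambda$ has degree at most one in $\theta$, and its part $\lambda_i(y)\theta^i$ satisfies $d''(\lambda_i\theta^i)=\alpha_2$. So $C_\alpha$ is a multiple of $\int\lambda_i(\gamma)\,\partial\gamma^i$. This is the correction $J$ of \cite[Part II]{GGW} evaluated on $\alpha_2$, and in both constructions its coefficient is fixed by the master equation.
\end{proof}

The main theorem of \cite{GGW} identifies the vertex algebra of the resulting factorization algebra with ${\rm CDO}_{X,\alpha_2}$. This proves the first assertion of Theorem C.

\section{The partition function in genus $g$}

\subsection{Zero modes}
Let $\Sigma$ be compact. Choose $(0,1)$-forms $e_1,\dots,e_g$ whose classes form a basis of $H^{0,1}(\Sigma)$. Together with $1$ they span a subalgebra $\cH$ of the Dolbeault complex. Let $P$ vanish on the $e_j$ and invert $\dbar$ on exact forms, with values in functions of mean zero. Then $P$ is a parametrix, and $K_P$ is a projection onto $\cH$.

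A zero mode is a field $\gamma=y+\sum_j\theta_je_j$ with values in $\cH$. On it we have $\gamma_P=\gamma$. By \eqref{MC}, each odd coordinate $\theta_j$ has the same differential as $\theta$ in \eqref{atiyah}. So the functions on the zero modes have zeroth cohomology $\bigoplus_kH^k(X,\Lambda^k(\Omega^1_X\otimes\CC^g))$. Moreover
\[
A_1=\sum_jx_je_j,\qquad x_j=-\theta_j^k\partial_kA,
\]
and $x_j$ is the Atiyah class in the $j$th copy of $\Omega^1_X$.

On zero modes $\Str(K_PAG_P^{-1})=(1-g)\tr A(y)$, which is independent of the $\theta_j$. So by \eqref{QME} the part $V^+$ of $V_P$ of positive degree in the $\theta_j$ is a cocycle. The other part records only the flat volume form on $X$ given by $\alpha_1$.

\begin{dfn}
The \emph{partition function} is $\Wit_\Sigma(X)=\exp(-[V^+])$.
\end{dfn}

The correction $C_\alpha$ does not contribute to $V^+$. Indeed, the term containing $\td_1$ sees only $y$, and the other term is $\lambda_i(y)\int\partial\gamma^i=0$. The terms of $W_P$ of degree at most two in $A_1$ are combinations of $\tr x_j$ and $\tr(x_ix_j)$. These are polarizations of $\ch_1$ and $\ch_2$, so they are exact. Lemma \ref{wheels} now gives
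\begin{equation}\label{det3}
\Wit_\Sigma(X)=Z(x)^{-1},\qquad Z(x)={\det}_3\Big(1+\sum_jPe_j\otimes x_j\Big),
\end{equation}
where $\det_3(1+Y)=\det\big((1+Y)e^{-Y+Y^2/2}\big)$.

With harmonic $e_j$, this formula depends only on the complex structure of $\Sigma$. Other choices give other coordinates on the zero modes, related by the renormalization group flow. Theorem C refers to the following choice.

\subsection{Schottky uniformization}
Let $D_{\pm1},\dots,D_{\pm g}\subset\CC$ be Jordan domains with smooth boundaries and disjoint closures, such that $L_j$ maps the exterior of $D_{-j}$ onto $D_j$. Every compact Riemann surface has such a presentation. Put $L_{-j}=L_j^{-1}$ and $x_{-j}=-x_j$.

For $1\le j\le g$, let $\nu_j$ be a function on the fundamental domain that equals $1$ near $\partial D_j$ and is supported in a thin collar of it. The forms $e_j=\dbar\nu_j$ descend to $\Sigma$. They pair with holomorphic one-forms by the periods along the $\partial D_j$, so they give a basis of $H^{0,1}(\Sigma)$.

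For the rest of this subsection the $x_j$ are complex $n\times n$ matrices. For $i=\pm1,\dots,\pm g$, consider the Hilbert space of $\CC^n$-valued holomorphic functions $\phi_i$ on the exterior of $D_i$ in $\mathbb P^1$, with square-integrable differential, modulo constants. On the sum of these spaces define the transfer operator
\[
(\cL_x\phi)_j=e^{x_j}\sum_{i\ne-j}\phi_i\circ L_{-j}.
\]
Its entries are compositions with maps of relatively compact image. Hence its singular values are at most $Ce^{|x|}c^m$ for some $c<1$. It follows that $\det(1-\cL_x)$ is entire in $x$, and that $\log|\det(1-\cL_x)|\le C'(1+|x|)^2$.

We compute this determinant by Ruelle's method \cite{Rue}. The diagonal entries of $\cL_x^k$ are sums of the operators $\phi\mapsto\rho(w)\,\phi\circ w^{-1}$ over the cyclically reduced words $w$ of length $k$. Composition with $w^{-1}$ has eigenvalues $q_w^m$ for $m\ge1$. Thus, for small $s$,
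\begin{equation}\label{product}
\det(1-s\cL_x)=\prod_{[w]}\prod_{m\ge1}\det\big(1-s^{|w|}q_w^m\rho(w)\big),
\end{equation}
where $|w|$ is the cyclically reduced length. The products in Theorem C mean the value of the left side at $s=1$. For $x=0$ this is the product of Montonen and Zograf; see \cite{MT,Tui}.

\begin{prop}\label{schottky}
Put
\[
Z'(x)=\det(1-\cL_x)\prod_{j=1}^g\det\frac{e^{x_j}-1}{x_j}.
\]
Then $Z'(0)\ne0$, and the Taylor series of $\log Z$ and $\log Z'$ agree in degrees $\ge3$.
\end{prop}

\begin{proof}
We first compare kernels. The kernel of $1+PA_1$ is the space of solutions $(u,v)$ of
\[
(\dbar+A_1)u=\sum_je_jv_j,\qquad v_j\in\CC^n,
\]
modulo the solutions with $u$ constant. On the fundamental domain substitute
\[
u=e^{-\nu_jx_j}\phi+\frac{1-e^{-\nu_jx_j}}{x_j}\,v_j
\]
in the $j$th collar, and $u=\phi$ elsewhere. The equation becomes $\dbar\phi=0$, and $u$ descends to $\Sigma$ exactly when
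\[
\phi-e^{x_j}\phi\circ L_{-j}+\frac{e^{x_j}-1}{x_j}\,v_j=0\quad\text{on }\partial D_j .
\]
Normalize $\phi(\infty)=0$, and use Cauchy's formula to write $\phi=\sum_i\phi_i$, with $\phi_i$ holomorphic outside $D_i$ and zero at $\infty$.

Split the condition on $\partial D_j$ into a part holomorphic outside $D_j$, a part holomorphic inside, and a constant. The outer part reads $\phi_j=(\cL_x\phi)_j$. The inner part, composed with $L_j$, reads $\phi_{-j}=(\cL_x\phi)_{-j}$. The constant part is $\frac{e^{x_j}-1}{x_j}v_j$ plus a bounded functional of $\phi$. So our kernel is isomorphic to that of a block triangular operator with determinant $Z'(x)$. In particular $Z'(0)\neq0$.

The same isomorphism holds when the $x_j$ have entries in an artinian $\CC$-algebra. Now restrict to a line $x=zx^0$. The order of vanishing at $z_0$ of the determinant of a holomorphic Fredholm family is the dimension of its kernel over $\CC[z]/(z-z_0)^M$ for large $M$. (Reduce to a finite matrix and take its Smith normal form.) Hence $Z/Z'$ is entire and has no zeros on the line.

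The operators $Pe_j$ have order $-1$ on a surface, so they lie in the Schatten class of exponent $5/2$. We have $|(1+z)e^{-z+z^2/2}|\le e^{C|z|^{5/2}}$, so Weyl's inequality shows that $Z$ has order at most $5/2$. We saw that $Z'$ has order at most $2$. By Hadamard's theorem, $\log(Z/Z')$ is a polynomial of degree at most two on each line through the origin.
\end{proof}

\begin{proof}[Proof of Theorem C]
The first assertion was proved after Proposition \ref{cdo}. Proposition \ref{schottky} is a sequence of polynomial identities, so it holds when the $x_j$ are the Atiyah classes. The terms of $\log Z'$ of degrees one and two are combinations of $\tr x_j$ and $\tr(x_ix_j)$, which are exact. By \eqref{det3}, therefore, $\Wit_\Sigma(X)=Z'(0)/Z'(x)$. Since $\tr x_j$ is exact, we may replace $x_j/(e^{x_j}-1)$ by $(x_j/2)/\sinh(x_j/2)$. Now apply \eqref{product}.
\end{proof}

\begin{rmk}
For $g=1$ the primitive classes are $L_1^{\pm1}$, and the formula is the usual $q$-expansion of the Witten class. By Yau's theorem, the hypotheses of Theorem C force a compact K\"ahler target to be flat. They also hold for the total space of a bundle $V$ on $\mathbb P^m$, $m\ge3$, such that $T_{\mathbb P^m}\oplus V$ is stably equivalent to $(\mathcal O(1)-1)^3$. For this target $\ch_3\ne0$.
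\end{rmk}

\end{document}
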